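\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\title{Semi-global estimates with loss of one derivative\\ under condition (P)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{dref}{Definition}[section]
\newtheorem{lemma}[dref]{Lemma}
\newtheorem{theo}[dref]{Theorem}
\newtheorem{prop}[dref]{Proposition}
\newenvironment{proof}{\par\noindent{{\bf Proof.}}}{\hfill$\Box$\medskip}
\newenvironment{proofof}{\par\noindent{{\bf Proof} of }}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}}

\begin{document}
\maketitle

\begin{abstract}
Let $P$ be a pseudodifferential operator of order $m$ satisfying the condition (P) of Nirenberg and Treves, and let $K$ be a compact set over which no bicharacteristic is trapped. H\"ormander proved in 1978 that, up to finitely many compatibility conditions, the equation $Pu=f\in H^s$ can be solved near $K$ with $u\in H^{s+m-1-\epsilon}$, for every $\epsilon>0$. We show that one can take $\epsilon=0$. This is optimal, and it was known for small $K$ by the theorem of Beals and Fefferman. For non-self-adjoint $h$-pseudodifferential operators we get a non-trapping estimate with the constant $\cO(h^{-1})\exp(\cO(1)|z-z_0|/h)$, without assuming that $z_0$ is on the boundary of the range of the symbol. The proof combines a factorization of the symbol on balls much larger than the uncertainty scale with a Carleman estimate on long time intervals.

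\medskip\centerline{\bf R\'esum\'e}
Soit $P$ un op\'erateur pseudodiff\'erentiel d'ordre $m$ v\'erifiant la condition (P), et soit $K$ un compact au-dessus duquel aucune bicaract\'eristique n'est capt\'ee. H\"ormander a d\'emontr\'e en 1978 qu'on peut r\'esoudre $Pu=f\in H^s$ pr\`es de $K$ avec $u\in H^{s+m-1-\epsilon}$, sous un nombre fini de conditions de compatibilit\'e. Nous montrons qu'on peut prendre $\epsilon=0$, ce qui est optimal. Nous obtenons aussi l'estimation semi-classique correspondante, sans supposer que le param\`etre spectral soit au bord de l'image du symbole. La preuve repose sur une factorisation locale du symbole et sur une in\'egalit\'e de Carleman en temps long.
\end{abstract}

\tableofcontents

\section{Introduction}\label{in}

This paper is about lower bounds for $P-z$, when $P$ is a non-self-adjoint pseudodifferential operator and $z$ is close to a value $z_0$ of the leading symbol $p$. In the semi-classical setting such bounds often fail. E.B.~Davies \cite{Da} and M.~Zworski \cite{Zw01} found quasi-modes with error $\cO(h^\infty)$ at the points where $i^{-1}\{p,\overline p\}>0$. On the boundary of the range of $p$, N.~Dencker, J.~Sj\"ostrand and Zworski \cite{DeSjZw} obtained resolvent bounds under a non-trapping condition. In the form given by Sj\"ostrand \cite[Theorem 1.1, case (A)]{Sj}, they read
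\begin{equation}\label{in.1}
\|(z-P)^{-1}\|\le \frac{C_0}{h}\exp\Big(\frac{C_0}{h}|z-z_0|\Big),\qquad |z-z_0|<C_1h\ln\frac1h .
\end{equation}
What is special about a boundary point is that $P-z_0$ reduces microlocally to an operator $hD_t+iq(t,y,hD_y)$ where $q$ has a fixed sign. The evolution is then well posed in one of the two time directions.

One would like to know what remains when $q$ takes both signs. If $t\mapsto q(t,y,\eta)$ changes sign, then the operator or its adjoint has quasi-modes, by the construction of Moyer and H\"ormander (see \cite[Section 26.4]{Ho}, and \cite{Pr} for the semi-classical version). The remaining possibility is that the sign depends on $(y,\eta)$ but not on $t$. This is the condition (P) of L.~Nirenberg and F.~Treves \cite{NiTr}, which characterizes the locally solvable differential operators of principal type. Under (P), the evolution is in general ill posed in both directions.

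In the classical theory, the factor $1/h$ in (\ref{in.1}) corresponds to the loss of one derivative compared to the elliptic case. There are two main results under condition (P):
\begin{itemize}
\item R.~Beals and C.~Fefferman \cite{BeFe}, extending the result of \cite{NiTr} for analytic symbols, proved solvability with loss of one derivative in a small neighborhood of a point. The neighborhood depends on the Sobolev index and on the lower order terms.
\item L.~H\"ormander \cite{Ho78}, \cite[Section 26.11]{Ho} proved solvability near any compact set satisfying a non-trapping condition, with loss of $1+\epsilon$ derivatives for every $\epsilon>0$.
\end{itemize}
For real symbols the $\epsilon$ is not needed, by the theorem of J.J.~Duistermaat and H\"ormander \cite{DuHo}. As far as we know, it has remained open whether it is needed under (P). Under the weaker condition $(\Psi)$, which still implies local solvability (Dencker \cite{De}, N.~Lerner \cite{Le06}), Lerner \cite{Le94} showed that the loss can be more than one derivative, even locally. The purpose of the present paper is to remove the $\epsilon$ from H\"ormander's theorem, and to prove the corresponding version of (\ref{in.1}).

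We now state the results and describe the proof.

Let $X$ be a smooth manifold of dimension $n$ and let $p$ be a smooth complex function on an open subset of $T^*X$. We say that $p$ satisfies {\it condition} (P) in an open set $\Omega$ if, for every $e\in C^\infty(\Omega;{\bf C})$, the function $\Im(ep)$ does not take both signs on any integral curve of $H_{\Re(ep)}$ along which $\Re(ep)=0$ and $e\ne0$. It is enough to check this for one nowhere vanishing $e$ with $d\Re(ep)\ne0$ on $p^{-1}(0)$, see \cite[Lemma 26.4.10, Theorem 26.4.12]{Ho}.

A subset of $p^{-1}(0)$ is called {\it invariant} if it contains the maximal integral curves of $H_{\Re p}$ and of $H_{\Im p}$ through each of its points. A set $\cK\subset p^{-1}(0)$ is called {\it non-trapping} if
\begin{equation}\label{in.2}
\cK\hbox{ has no non-empty invariant subset.}
\end{equation}
In other words, one can leave $\cK$ from any of its points by following finitely many integral curves of $\pm H_{\Re p}$, $\pm H_{\Im p}$. In particular $dp\ne0$ on $\cK$.

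We first let $P$ be a properly supported classical pseudodifferential operator of order $m$ on $X$, with homogeneous principal symbol $p$ on $T^*X\setminus0$.

\begin{theo}\label{in1}
Let $K\subset X$ be compact and let $\cK$ be the part of $p^{-1}(0)$ over $K$. Assume that $\cK$ is non-trapping and that $p$ satisfies {\rm (P)} in a conic neighborhood of $\cK$. Then
$$N(K)=\{v\in{\mathcal E}'(K);\ P^*v=0\}$$
is a finite dimensional space of smooth functions, and $K$ has a neighborhood $V$ with the following property. For every $s\in\R$ and every $f\in H^s_{\rm loc}(X)$ orthogonal to $N(K)$, there exists
$$u\in H^{s+m-1}_{\rm loc}(X)\quad\hbox{such that}\quad Pu=f\hbox{ in }V.$$
\end{theo}

The exponent cannot be improved, even for $P=D_{x_1}$ when $n\ge2$. H\"ormander assumes that every point of $\cK$ lies on a compact semi-bicharacteristic interval with no end point in $\cK$. That implies (\ref{in.2}). Indeed, on a closed invariant set $H_{\Re(ep)}$ is a real combination of $H_{\Re p}$ and $H_{\Im p}$, so by Bony's theorem (recalled in Section \ref{re}) no semi-bicharacteristic can leave it.

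Theorem \ref{in1} follows by duality from a regularity result. Let $\WF_s(u)$ be the set of points in $T^*X\setminus0$ where $u$ is not microlocally in $H^s$.

\begin{theo}\label{in2}
Let $u\in{\mathcal D}'(X)$ and $Pu\in H^s_{\rm loc}(X)$, so that $\cK=\WF_{s+m-1}(u)$ is contained in $p^{-1}(0)$. Assume that $\cK$ is non-trapping and has compact projection in $X$, and that $p$ satisfies {\rm (P)} in a conic neighborhood of $\cK$. Then $\cK$ is empty, that is, $u\in H^{s+m-1}_{\rm loc}(X)$.
\end{theo}

In the semi-classical case we use the framework of \cite{Sj}. Thus $X$ is $\R^n$ or a compact manifold, and $P$ is an $h$-pseudodifferential operator with symbol $\sim p+hp_1+\dots$, in the class defined by an order function or in a class $S^m_{1,0}$ respectively. A function $\chi\in C_0^\infty(T^*X)$ and its $h$-quantization are denoted by the same letter.

\begin{theo}\label{in3}
Let $z_0\in{\bf C}$, $\chi\in C_0^\infty(T^*X)$ and $\cK=p^{-1}(z_0)\cap\chi^{-1}(1)$. Assume that $\cK$ is non-trapping for $p-z_0$ and that $p-z_0$ satisfies {\rm (P)} in a neighborhood of $\cK$. Then there is a constant $C_0>0$ such that
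\begin{equation}\label{in.3}
\|u\|\le C_0\exp\Big(\frac{C_0}{h}|z-z_0|\Big)\Big(\frac1h\|(P-z)u\|+\|(1-\chi)u\|\Big)
\end{equation}
for $u\in C_0^\infty(X)$ and $|z-z_0|\le C_1h\ln\frac1h$. Here $C_1>0$ is arbitrary and $h>0$ is small enough depending on $C_1$.
\end{theo}

The point $z_0$ may lie in the interior of the range of $p$. When $\Re(p-z_0)\ge0$, one recovers (\ref{in.1}) under the ellipticity assumptions of \cite{Sj}. Neither the factor $1/h$ nor the form of the exponential can be improved. See Section \ref{ex}.

The main problem is to estimate $hD_t+iq(t,y,hD_y)$ on a time interval of arbitrary length. In \cite{BeFe}, phase space is cut into boxes on which $q$ has a fixed sign, or factorizes, or is $\cO(h)$. The cutting produces errors of the same order as the quantity to be estimated, and these are absorbed by taking the time interval short. We keep the scale function of Beals and Fefferman but treat the errors differently, in three steps.

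First (Section \ref{fa}), we stop the decomposition at the radius $h^{6/13}$, well above the uncertainty scale $h^{1/2}$. On the smallest balls $q$ is nearly a polynomial of degree two. Condition (P) then forces the polynomials $q(t,\cdot)$ to be nearly of one sign or nearly proportional to each other. So on {\it every} ball we get
$$q(t,Y)=a(t,Y)b(Y)+\cO(h),\qquad a\ge0,\quad Y=(y,\eta).$$

Second (Section \ref{ev}), we prove a Carleman estimate for such factorized symbols, on any time interval and with no assumption on the zeros of $a$ and $b$. The weight makes the errors from the cutting as small as we wish. The multiplier is built from a bounded function of the quantization of $b$. Its treatment by commutator estimates goes back to \cite{NiTr}, and multipliers that increase with $t$ are central in \cite{De, Le06}. The weights are convexified as in \cite[Chapter 28]{Ho}. Related uses of weights occur for vector fields satisfying (P) in \cite{StTr}, and for limiting Carleman weights in \cite{KeSjUh}.

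Third (Section \ref{re}), we pass to global statements. H\"ormander studies the supremum of the $s$ for which $u$ is microlocally in $H^s$, and this function does not see the end point. Moreover, $H^s$ regularity for a fixed $s$ does not propagate along two-dimensional bicharacteristics. We propagate instead a family of inequalities of the form
$$\|\chi u\|\le e^{C\lambda}\,(\hbox{data})+e^{-\lambda}\|u\|,$$
as is done in quantitative unique continuation \cite{LeRo, LaLe}. The geometric argument is a short version of the one in \cite{Ho78}. The standard facts from the semi-classical calculus that we use can be found in \cite{DiSj, Zw}.

Section \ref{ex} contains examples and remarks.

\section{Symbols satisfying (P) and their local factorizations}\label{fa}

Let $I=[0,T]$, where $T>0$ is arbitrary, and let $Y=(y,\eta)\in\R^{2d}$. Let $S(1)$ be the space of functions of $Y$ that are bounded with all their derivatives, and put $\cS=C(I;S(1))$. In this section $q\in\cS$ is real and
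\begin{equation}\label{fa.1}
q(t,Y)\,q(t',Y)\ge0\quad\hbox{for all }t,t'\in I,\ Y\in\R^{2d}.
\end{equation}
For small $h>0$, define
\begin{equation}\label{fa.2}
r(Y)=\max\Big(h^{6/13},\ \max_{t\in I}|q(t,Y)|^{1/2},\ \max_{t\in I}|\nabla_Yq(t,Y)|\Big).
\end{equation}
This function is bounded. By Taylor's formula $r(Y')\le r(Y)+C|Y-Y'|$, so it is also Lipschitz, uniformly in $h$. Given $Y_0$, we put $r=r(Y_0)$ and
\begin{equation}\label{fa.3}
\widetilde q(t,Z)=r^{-2}q(t,Y_0+rZ),\qquad \widetilde h=h/r^2\le h^{1/13}.
\end{equation}
The $h$-Weyl quantization of $q/h$ is unitarily equivalent to the $\widetilde h$-Weyl quantization of $\widetilde q/\widetilde h$. The $Z$-derivatives of $\widetilde q$ of order $\le2$ are uniformly bounded for $|Z|\le1$, and those of each order $\ge3$ are $\cO(r)$ everywhere.

\begin{prop}\label{fa1}
There are $\epsilon_0>0$ and a bounded subset of $\cS$, both independent of $Y_0$ and $h$, such that
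\begin{equation}\label{fa.4}
\widetilde q(t,Z)=a(t,Z)\,b(Z)+\widetilde h\,c_1(t,Z),\qquad t\in I,\ |Z|\le\epsilon_0,
\end{equation}
where $a,b,c_1$ are real elements of that subset, $a\ge0$, and $b$ is independent of $t$.
\end{prop}

We shall use the S-lemma of Yakubovich (see \cite{PoTe}): {\it if $Q,G$ are real quadratic forms on $\R^N$, if $G$ takes a positive value, and if $Q\ge0$ wherever $G\ge0$, then $Q\ge\alpha G$ for some constant $\alpha\ge0$.}

\medskip
\begin{proof}
It suffices to construct $a,b,c_1$ with uniform bounds on a ball of fixed radius, since we can then multiply them by a non-negative cutoff function.

Assume first that $r>h^{6/13}$. Then there is a $t_*\in I$ such that $b=\widetilde q(t_*,\cdot)$ satisfies $\max(|b(0)|,|\nabla b(0)|)=1$. If $|b(0)|$ is larger than a small fixed constant, then $|b|$ is bounded from below on a fixed ball, and we take $a=\widetilde q/b$. Otherwise $b$ can be used as a coordinate on a fixed ball, and it vanishes close to the center. Since $b\widetilde q\ge0$, the function $\widetilde q(t,\cdot)$ vanishes where $b$ does, and Taylor's formula gives uniform bounds for $a=\widetilde q/b$ and its derivatives on a smaller fixed ball. In both cases $a\ge0$ and $c_1=0$.

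Now let $r=h^{6/13}$, so that $r=\widetilde h^6$. If $\pm\widetilde q\ge-\widetilde h$ on $I\times\{|Z|\le1\}$ for one of the two signs, we take $a=\pm\widetilde q+\widetilde h$, $b=\pm1$, $c_1=\mp1$. In the remaining case there are $t_\pm\in I$ and $|Z_\pm|\le1$ with $\pm\widetilde q(t_\pm,Z_\pm)>\widetilde h$. By (\ref{fa.1}), the function $g=\widetilde q(t_+,\cdot)+\widetilde q(t_-,\cdot)$ satisfies
\begin{equation}\label{fa.5}
\pm g(Z_\pm)>\widetilde h,\qquad g(Z)\,\widetilde q(t,Z)\ge0\ \hbox{ on }I\times\R^{2d}.
\end{equation}

Let $Q_t$ and $G$ be the quadratic forms on $\R^{1+2d}$ such that $Q_t(1,Z)$ and $G(1,Z)$ are the Taylor polynomials of degree two of $\widetilde q(t,\cdot)$ and $g$ at $0$. They are uniformly bounded. With $\omega(Z)=(1,Z)/\langle Z\rangle$, we have
$$
\langle Z\rangle^{-2}\,\widetilde q(t,Z)=Q_t(\omega(Z))+\cO(r|Z|),
$$
and similarly for $g$. The remainder is $\cO(\widetilde h^3)$ when $|Z|\le\widetilde h^{-3}$. Moreover, every unit vector is at distance $\cO(\widetilde h^3)$ from $\omega(Z)$ or $-\omega(Z)$ for some such $Z$. Hence (\ref{fa.5}) shows that with $\epsilon=C\widetilde h^3$, for a suitable constant $C$, we have on the unit sphere
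$$
\pm G\ge\epsilon\ \Longrightarrow\ \pm Q_t\ge-\epsilon .
$$
Also $\pm G(\omega_\pm)\ge\widetilde h/3$ for $\omega_\pm=\omega(Z_\pm)$. We apply the S-lemma to the forms $\pm Q_t+\epsilon|\cdot|^2$ and $\pm G-\epsilon|\cdot|^2$. It gives $\alpha_\pm\ge0$, depending on $t$, such that
$$
\pm Q_t+\epsilon\ge\alpha_\pm(\pm G-\epsilon)\quad\hbox{on the unit sphere.}
$$
Evaluating at $\omega_\pm$, we get $\alpha_\pm=\cO(1/\widetilde h)$. Therefore
$$
\alpha_+G-C\widetilde h^2\le Q_t\le\alpha_-G+C\widetilde h^2\quad\hbox{on the unit sphere.}
$$
Evaluating once more at $\omega_+$ and $\omega_-$, we get $\alpha_+-\alpha_-=\cO(\widetilde h)$. Thus $Q_t=\alpha_+G+\cO(\widetilde h)$.

Fix a Euclidean norm on the quadratic forms, and let $a(t)G/\|G\|$ be the point of the ray $[0,\infty[\,G$ closest to $Q_t$. Then $a\ge0$ is continuous and uniformly bounded, and (\ref{fa.4}) holds for $|Z|\le1$ with $b(Z)=G(1,Z)/\|G\|$.
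\end{proof}

\section{Evolution equations in weighted spaces}\label{ev}

Let $\sigma^w$ denote the $h$-Weyl quantization in $Y$. We consider
\begin{equation}\label{ev.1}
L=\partial_t-\frac1hq^w-c^w,
\end{equation}
acting on $H_0^1(I;L^2(\R^d))$. Norms of functions are taken in $L^2(I\times\R^d)$. Here $q$ is real and $c$ is complex, $q$ and $c/\lambda$ vary in bounded subsets of $\cS$, and
\begin{equation}\label{ev.2}
1\le\lambda\le M\ln\frac1h .
\end{equation}
The number $M$ is arbitrary, and $h$ is always small enough depending on $M$. The constants $C$ depend on $T$ and on the bounded sets, but not on $\lambda$, $M$, $h$. Notice that $e^{C\lambda}\cO(h^\infty)=\cO(h^\infty)$. Notice also that the assumptions remain valid if $\lambda$ is replaced by a fixed larger multiple of itself, so constant factors in front of $e^{-\lambda}$ can be removed.

We begin with the factorized case,
\begin{equation}\label{ev.3}
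q(t,Y)=a(t,Y)b(Y),\qquad a\ge0,
\end{equation}
where $a$ and $b$ are real and vary in a bounded subset of $\cS$. For real $\psi_0$ in a bounded subset of $S(1)$,and constants $\kappa,C_*>0$, put
\begin{equation}\label{ev.4}
\psi(t,Y)=\psi_0(Y)-\int_0^t(T+1-s)\,a(s,Y)\,ds,\qquad \phi=e^{\kappa\psi},
\end{equation}
\begin{equation}\label{ev.5}
\Lambda=C_*\lambda,\qquad \Phi=\Lambda\phi-\int_0^t\Re c\,ds,\qquad E=\exp\Phi^w.
\end{equation}

\begin{prop}\label{ev1}
Assume (\ref{ev.3}). There are constants $\kappa,C>0$ such that, for every fixed $C_*\ge C$ and for $h$ small enough,
\begin{equation}\label{ev.6}
\|Ew\|\le C\|ELw\|,\qquad w\in H^1_0(I;L^2).
\end{equation}
\end{prop}

The proof uses functions of the bounded self-adjoint operator
$$B=\frac{1}{h\Lambda}b^w.$$
Call a function $g$ on $\R$ {\it admissible} if $g'(s)=\int e^{i\xi s}\,d\nu(\xi)$, where $\int(1+|\xi|)\,|d\nu|<\infty$. This holds if $g'$ is the sum of a constant and a function in $C_0^\infty$. It also holds if $g$ is a symbol of order $1/2$, since the Fourier transform of $g'$ is then $\cO(|\xi|^{-1/2})$ near $0$ and rapidly decreasing.

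\begin{lemma}\label{ev2}
If $g$ is admissible and $\sigma$ is in a bounded subset of $S(1)$, then in operator norm
\begin{equation}\label{ev.7}
[g(B),\sigma^w]=\frac1{i\Lambda}g'(B)(H_b\sigma)^w+\cO(\Lambda^{-2}),\qquad [g'(B),\sigma^w]=\cO(\Lambda^{-1}).
\end{equation}
If each of $A_1,A_2,A_3$ is of the form $g(B)$ or $\sigma^w$, then $[A_1,[A_2,A_3]]=\cO(\Lambda^{-2})$.
\end{lemma}

\begin{proof}
By the calculus, $[B,\sigma^w]=(i\Lambda)^{-1}(H_b\sigma+\cO(h^2))^w$ and $[B,[B,\sigma^w]]=\cO(\Lambda^{-2})$. For any bounded operator $A$ we have $\|[e^{i\xi B},A]\|\le|\xi|\,\|[B,A]\|$ and
\begin{equation}\label{ev.8}
[g(B),A]=\int\!\!\int_0^1e^{i\theta\xi B}\,[B,A]\,e^{i(1-\theta)\xi B}\,d\theta\,d\nu(\xi).
\end{equation}
The inequality gives the second part of (\ref{ev.7}). The first part follows by commuting $[B,\sigma^w]$ to the right in (\ref{ev.8}). Two applications of (\ref{ev.8}) give
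$$\|[g_1(B),[g_2(B),\sigma^w]]\|\le C\|[B,[B,\sigma^w]]\|=\cO(\Lambda^{-2}).$$
The other double commutators are estimated by means of (\ref{ev.7}) and the fact that $[\sigma_1^w,\sigma_2^w]=\cO(h)$.
\end{proof}

\begin{proofof} Proposition \ref{ev1}.

{\it The weight.} We have $\partial_t\phi=a\mu$, where $\mu=-\kappa(T+1-t)\phi$, and
$$
\partial_t\mu=\kappa\phi\,\big(1+\kappa(T+1-t)^2a\big)\ge\kappa\phi\,(1+\kappa a).
$$
Since $a\ge0$ has bounded second derivatives, $|\nabla_Ya|\le C\sqrt a$. Hence
$$
H_b(aH_b\phi)=\kappa\phi\,\big(\kappa a(H_b\psi)^2+(H_ba)(H_b\psi)+aH_b^2\psi\big)\ge-C\kappa\phi\sqrt a,
$$
with $C$ independent of $\kappa$. We fix $\kappa$ so large that $1+\kappa a-C\sqrt a\ge1/2$. Then there is a constant $c_0>0$ such that
\begin{equation}\label{ev.9}
\partial_t\mu\ge2c_0,\qquad \partial_t\mu+H_b(aH_b\phi)\ge2c_0 .
\end{equation}

{\it The conjugated operator.} For $|\theta|\le1$, the norm of $E^\theta=\exp(\theta\Phi^w)$ is bounded by a power of $1/h$. Each commutation with $\Phi^w$ gains a factor $h\Lambda$. So Taylor's formula in $\theta$ gives the asymptotic expansion in operator norm,
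\begin{equation}\label{ev.10}
E^\theta\sigma^wE^{-\theta}\sim\sum_{k\ge0}\frac{\theta^k}{k!}({\rm ad}_{\Phi^w})^k\sigma^w ,
\end{equation}
where the $k$th term is $\cO((h\Lambda)^k)$. Moreover $(\partial_tE)E^{-1}=\int_0^1E^\theta(\partial_t\Phi)^wE^{-\theta}d\theta$. It follows that
$$
L_\Phi:=ELE^{-1}=L-(\partial_t\Phi)^w-i\{q,\Phi\}^w+\cO(h^{1/2}).
$$
Put $A=a^w$ and write $A_1\circ A_2=\frac12(A_1A_2+A_2A_1)$. Recall that $\sigma_1^w\circ\sigma_2^w=(\sigma_1\sigma_2)^w+\cO(h^2)$. Since $\partial_t\Phi=\Lambda a\mu-\Re c$, we get
\begin{equation}\label{ev.11}
L_\Phi=\partial_t-\Lambda A\circ(B+\mu^w)-i\Lambda v^w+\cO(h^{1/2}),
\end{equation}
where $v$ is real and
$$
v=aH_b\phi+b\{a,\phi\}+\cO(1/C_*)\quad\hbox{in }\cS .
$$
From now on the constants are independent of $C_*$, once $h$ is small enough. Note that $1/\Lambda\le1/C_*$.

{\it The multiplier.} Let $R$ be a fixed upper bound for $|\mu|$. Choose an odd function $f$ such that $f'\in C_0^\infty(\R;[0,1])$, $f(s)=s$ for $|s|\le R+1$, and $s-f(s)=\exp(-1/(s-R-1))$ for $s$ slightly larger than $R+1$. Put $\varrho(s)=s-f(s)$. Then
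\begin{equation}\label{ev.12}
\varrho=k_+^2-k_-^2,\qquad f\varrho=k_0^2+R(k_+^2+k_-^2),
\end{equation}
where $k_\pm=\max(\pm\varrho,0)^{1/2}$ and $k_0=((|f|-R)|\varrho|)^{1/2}$ are smooth symbols of order $1/2$. The functions $f,\varrho,k_0,k_\pm$ are admissible. Our multiplier is
$$W=f(B)+\mu^w.$$
It is self-adjoint and uniformly bounded. Integrating $\frac d{dt}(Ww|w)_{L^2(\R^d)}$ over $I$ and using (\ref{ev.11}), we obtain
\begin{equation}\label{ev.13}
-2\Re(L_\Phi w|Ww)=\big((G_1+2\Lambda G_2)w\,\big|\,w\big)+\cO(h^{1/2})\|w\|^2,
\end{equation}
where
$$
G_1=(\partial_t\mu)^w+i\Lambda[W,v^w],\qquad G_2=W\circ\big(A\circ(B+\mu^w)\big).
$$

{\it The term $G_1$.} We have $\Lambda[\mu^w,v^w]=\cO(h\Lambda)$, and (\ref{ev.7}) gives
$$i\Lambda[f(B),v^w]=f'(B)(H_bv)^w+\cO(1/\Lambda).$$
The term $b\{a,\phi\}$ in $v$ contributes $\cO(h\Lambda)$ to the right hand side, because $H_bb=0$ and $f'(B)b^w=h\Lambda f'(B)B=\cO(h\Lambda)$. Thus
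$$
G_1=(1-f'(B))(\partial_t\mu)^w+f'(B)\big(\partial_t\mu+H_b(aH_b\phi)\big)^w+\cO(1/C_*).
$$
By (\ref{ev.9}), the two symbols can be written as $c_0+\sigma_1^2$ and $c_0+\sigma_2^2$, with $\sigma_j$ real and bounded in $\cS$. Using (\ref{ev.7}) again, we get
\begin{equation}\label{ev.14}
G_1=c_0+\sigma_1^w(1-f'(B))\sigma_1^w+\sigma_2^wf'(B)\sigma_2^w+\cO(1/C_*)\ge c_0-\frac C{C_*}.
\end{equation}

{\it The term $G_2$.} We use the identities
\begin{align*}
(A_1\circ A_2)\circ A_3-A_1\circ(A_2\circ A_3)&=\tfrac14[A_2,[A_1,A_3]],\\
A_1^2\circ A_2-A_1A_2A_1&=\tfrac12[A_1,[A_1,A_2]].
\end{align*}
Since $B+\mu^w=W+\varrho(B)$, these identities, Lemma \ref{ev2} and (\ref{ev.12}) give, modulo $\cO(\Lambda^{-2})$,
\begin{align*}
G_2&\equiv WAW+(f\varrho)(B)\circ A+\varrho(B)\circ(a\mu)^w\\
&\equiv WAW+k_0(B)Ak_0(B)+\sum_\pm k_\pm(B)\,\big(a(R\pm\mu)\big)^w\,k_\pm(B).
\end{align*}
In the first line we also replaced $\mu^w\circ A$ by $(a\mu)^w$. This costs $\cO(h)$, since $\varrho(B)=\cO(1/h)$. The symbols $a$ and $a(R\pm\mu)$ are non-negative, so their quantizations are $\ge-Ch^2$ by the Fefferman--Phong inequality. As $k_0(B)$ and $k_\pm(B)$ are $\cO(h^{-1/2})$, we conclude that
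\begin{equation}\label{ev.15}
2\Lambda G_2\ge-C/\Lambda .
\end{equation}

For $C_*$ large and $h$ small, (\ref{ev.13})--(\ref{ev.15}) give $\frac{c_0}2\|w\|^2\le C\|L_\Phi w\|\,\|w\|$. Replacing $w$ by $Ew$, we get (\ref{ev.6}).
\end{proofof}

We shall use the estimate in the following form.

\begin{prop}\label{ev3}
Assume (\ref{ev.3}) and fix $\delta>0$. Let $\chi_+,\chi_-$ belong to a bounded subset of $\cS$, and assume that for some $\ell$ in a fixed bounded interval,
$$\psi\ge\ell+\delta\hbox{ on }\supp\chi_+,\qquad\psi\le\ell\hbox{ on }\supp\chi_-.$$
If $w\in H_0^1(I;L^2)$ and $Lw=f_1+\chi_-^wf_2$, then
\begin{equation}\label{ev.16}
\|\chi_+^ww\|\le e^{C\lambda}\|f_1\|+e^{-\lambda}\|f_2\|.
\end{equation}
\end{prop}

\begin{proof}
Define $\Phi_1$ and $E_1$ as in (\ref{ev.5}), with $e^{\kappa\psi}$ replaced by a smooth function of $\psi$ that equals $e^{\kappa\psi}$ for $\psi\le\ell+\delta/4$ and is everywhere $\le e^{\kappa(\ell+\delta/3)}$. Then
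$$
(E-E_1)\chi_-^w=\int_0^1E^{1-\theta}(\Phi-\Phi_1)^w\big(E_1^\theta\chi_-^wE_1^{-\theta}\big)E_1^\theta\,d\theta=\cO(h^\infty)
$$
by (\ref{ev.10}), since $\Phi-\Phi_1$ vanishes near $\supp\chi_-$. Applying the sharp G\aa rding inequality to $\Phi_1^w$, we get the first of the estimates
$$
\|E\chi_-^w\|\le\exp\big(\Lambda e^{\kappa(\ell+\delta/3)}+C\lambda\big),\qquad
\|\chi_+^wE^{-1}\|\le\exp\big(-\Lambda e^{\kappa(\ell+2\delta/3)}+C\lambda\big).
$$
The second one follows in the same way after taking adjoints. Here $C$ is independent of $C_*$. By (\ref{ev.6}),
$$
\|\chi_+^ww\|\le C\|\chi_+^wE^{-1}\|\,\big(\|E\|\,\|f_1\|+\|E\chi_-^w\|\,\|f_2\|\big),
$$
and it only remains to fix $C_*$ large enough.
\end{proof}

We can now drop the factorization assumption.

\begin{prop}\label{ev4}
Let $q\in\cS$ satisfy (\ref{fa.1}), and let $\chi,\chi'\in C_0^\infty(\R^{2d})$ with $\chi'=1$ near $\supp\chi$. Then
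\begin{equation}\label{ev.17}
\|\chi^ww\|\le e^{C\lambda}\|\chi'^wLw\|+e^{-\lambda}\|w\|,\qquad w\in H_0^1(I;L^2).
\end{equation}
\end{prop}

\begin{proof}
Recall that $r$ in (\ref{fa.2}) is bounded and Lipschitz. If $\epsilon_1\in\,]0,\epsilon_0]$ is small enough, we can therefore choose $\cO(h^{-d})$ points $Y_\nu\in\supp\chi$ with the following properties, where $r_\nu=r(Y_\nu)$ (see \cite[Section 1.4]{Ho}). The balls $B(Y_\nu,\epsilon_1r_\nu/4)$ cover $\supp\chi$. The balls $B(Y_\nu,\epsilon_1r_\nu)$ have uniformly bounded overlap and lie in a fixed compact set near which $\chi'=1$.

For $j=1,2,3$, fix a real $\theta_j\in C_0^\infty(\R^{2d})$, equal to $1$ for $|Z|\le j\epsilon_1/4$ and supported in $|Z|<(j+\frac12)\epsilon_1/4$. Put $\theta_{j,\nu}(Y)=\theta_j((Y-Y_\nu)/r_\nu)$. The operator $\sum_\nu(\theta_{j,\nu}^w)^2$ belongs to the calculus in which each derivative of a symbol costs a factor $h^{-6/13}$. Its symbol is bounded in that class and equals $\sum_\nu\theta_{j,\nu}^2+\cO(h^{1/13})$. So the operator is uniformly bounded, and it is elliptic on $\supp\chi$. Hence
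\begin{equation}\label{ev.18}
\sum_\nu\|\theta_{j,\nu}^ww\|^2\le C\|w\|^2,\qquad
\|\chi^ww\|^2\le C\sum_\nu\|\theta_{1,\nu}^ww\|^2+\cO(h^\infty)\|w\|^2 .
\end{equation}

Fix $\nu$ and make the rescaling (\ref{fa.3}) at $Y_\nu$. The rescaled symbol $c/\lambda$ is still bounded in $\cS$. We also have $\lambda\le13M\ln(1/\widetilde h)$ and $\cO(\widetilde h^\infty)=\cO(h^\infty)$. With the notation of Proposition \ref{fa1}, and with $\widetilde h$-quantizations, put
$$L'=\partial_t-\widetilde h^{-1}(ab)^w-(c+c_1)^w.$$
Then $(L-L')\theta_2^w=\cO(h^\infty)$. The commutator $[L,\theta_2^w]$ is uniformly bounded, and all the terms in the expansion of its symbol are supported in $\supp\nabla\theta_2$. Let $\chi_-\in C_0^\infty$ be equal to $1$ near that set and vanish near $\supp\theta_1$. Then
$$
L'\theta_2^ww=\theta_2^wLw+\chi_-^w[L,\theta_2^w]\theta_3^ww+\cO(h^\infty)w .
$$
Choose $\psi_0$ equal to $0$ on $\supp\chi_-$ and equal to a large constant on $\supp\theta_1$. The integral in (\ref{ev.4}) is bounded uniformly in $\nu$, so Proposition \ref{ev3} applies to $L'$ with $\chi_+=\theta_1$, $\ell=0$, $\delta=1$, and with constants independent of $\nu$. In the original variables it gives
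$$
\|\theta_{1,\nu}^ww\|\le e^{C\lambda}\|\theta_{2,\nu}^wLw\|+Ce^{-\lambda}\|\theta_{3,\nu}^ww\|+\cO(h^\infty)\|w\|.
$$

Apply this to $\chi'^ww$ in place of $w$, and note that $\theta_{2,\nu}^w[L,\chi'^w]$ and $\chi^w(1-\chi'^w)$ are $\cO(h^\infty)$. Taking the $\ell^2$ norm in $\nu$ and using (\ref{ev.18}), we get (\ref{ev.17}) up to constant factors. These are removed by increasing $\lambda$.
\end{proof}

\section{The semi-global estimates}\label{re}

We treat Theorems \ref{in2} and \ref{in3} together.

In the case of Theorem \ref{in3} we may assume that $z_0=0$. We put $\cM=T^*X$ and $\omega=\{\chi\ne1\}$.

In the case of Theorem \ref{in2}, called the homogeneous case below, we first multiply $u$ by a function $\zeta\in C_0^\infty(X)$ equal to $1$ near the projection of $\cK$. This affects neither the assumptions nor $\cK$, because $[P,\zeta]$ is of order $m-1$ and is smoothing near $\cK$. We may then assume that $X$ is compact. We put $\cM=T^*X\setminus0$ and $\omega=\cM\setminus\cK$. In the semi-classical estimates, $P$ will stand for $h^mP$, which is an $h$-pseudodifferential operator with leading symbol $p$ microlocally on $\cM$, and we take $z=0$.

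In both cases $p^{-1}(0)\setminus\omega=\cK$.

\begin{dref}\label{re1}
A point $\rho\in\cM$ is {\em controlled} if there are $\chi_1,\chi_2\in C_0^\infty(\cM)$ with $\chi_1(\rho)\ne0$, a function $\chi_0\in C_0^\infty(\omega)$ and a constant $C$, such that
\begin{equation}\label{re.1}
\|\chi_1u\|\le e^{C\lambda}\Big(\frac1h\|\chi_2(P-z)u\|+\|\chi_0u\|\Big)+e^{-\lambda}\|u\|,\qquad u\in C_0^\infty(X),
\end{equation}
whenever $1+|z|/h\le\lambda\le M\ln\frac1h$. Here $M$ is arbitrary and $h$ is small enough depending on $M$. We let $F$ be the set of points that are not controlled.
\end{dref}

Replacing $\lambda$ by $N\lambda$, we can change the last term in (\ref{re.1}) to $e^{-N\lambda}\|u\|$ for any fixed $N$, at the price of increasing $C$. Thus an estimate of this type remains of the same type after multiplication by $e^{C'\lambda}$, and terms $\cO(h^\infty)\|u\|$ can be ignored. By a partition of unity and elliptic parametrices, we get (\ref{re.1}), for suitable $\chi_0,\chi_2$, with $\chi_1$ replaced by any operator whose symbol is uniformly bounded with all its derivatives and is supported, modulo $\cO(h^\infty)$, in a fixed compact set of controlled points.

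The points of $\omega$ are controlled, and so are those where $p\ne0$. Hence $F$ is a closed subset of $\cK$. In the homogeneous case $F$ is conic, as we see by replacing $h$ with a constant multiple of $h$. Our aim is to show that $F$ is empty.

We need the standard normal form (cf.\ \cite[Proposition 26.4.13]{Ho}), with a prescribed time function.

\begin{lemma}\label{re2}
Let $\gamma\subset p^{-1}(0)$ be a point, or a compact embedded arc to which both $H_{\Re p}$ and $H_{\Im p}$ are tangent. Let $t$ be a real smooth function with $H_pt\ne0$ on $\gamma$. Then $t$ can be completed to symplectic coordinates $(t,\tau,Y)\in\R^2\times\R^{2(n-1)}$ near $\gamma$, such that $\tau=0$ and $Y=0$ on $\gamma$, and
\begin{equation}\label{re.2}
p=e\cdot(\tau+iq(t,Y)),\qquad e\ne0,\quad q\hbox{ real}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\tau$ is real and vanishes on $\gamma$, that $\{\tau,t\}=1$, and that $H_\tau$ is tangent to $\gamma$ when $\gamma$ is an arc. Then $(t,\tau)$ can be completed to symplectic coordinates near $\gamma$, with $Y=0$ on $\gamma$. Indeed, we take Darboux coordinates on a common level set of $t$ and $\tau$, centered at a point of $\gamma$, and transport them by the commuting flows of $H_t$ and $H_\tau$.

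A first such function $\tau_0$ is obtained by solving $H_t\tau_0=-1$ with $\tau_0=0$ on the hypersurface $\Re(p/H_pt)=0$. In the corresponding coordinates $\partial_{\tau_0}p\ne0$ on $\gamma$. Malgrange's division theorem and a partition of unity in $t$ give
$$e_1p=\tau_0+\alpha+iq$$
near $\gamma$, where $\alpha,q$ are real and independent of $\tau_0$. Differentiating in $\tau_0$, we see that $e_1\ne0$ on $\gamma$. Now $\tau=\tau_0+\alpha$ also has the properties above, because $H_\tau=\Re(e_1H_p)$ on $\gamma$. Since $H_tq=0$, we get (\ref{re.2}) in the coordinates associated with $\tau$.
\end{proof}

Assume that $\gamma\subset\cK$. We shrink the coordinate neighborhood to a product, with $t$ in an open interval $J$, in which (P) holds. The integral curves of $H_\tau$ are the $t$-lines, so $q$ satisfies (\ref{fa.1}) there. After multiplication by a non-negative cutoff function and a further shrinking, we may assume that $q\in C_0^\infty$ and that (\ref{fa.1}) holds everywhere.

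Let $U$ be a uniformly bounded, compactly microlocalized Fourier integral operator that quantizes the change of coordinates and is elliptic in our neighborhood. Microlocally there, we have the usual factorization modulo $\cO(h^\infty)$,
\begin{equation}\label{re.3}
U(P-z)U^{-1}\equiv Q\,(hD_t+iq^w+ihc^w)=-ihQL .
\end{equation}
Here $Q$ is elliptic, $L$ is as in (\ref{ev.1}), and $c=c(t,Y;z,h)$ is such that $c/(1+|z|/h)$ is bounded with all its derivatives in $(t,Y)$. To obtain it, one divides the successive error terms by $\tau+iq$, adding the quotient to $Q$ and the remainder, which is independent of $\tau$, to $ihc$. The first error is $\cO(h+|z|)$, and each step gains another such factor. We put $\rho(t)=(t,0,0)$.

\begin{prop}\label{re3}
Let $t_1<t_0<t_2$ belong to $J$ and let $\rho(t_1)\notin F$. Assume one of the following:
\begin{itemize}
\item[\rm(a)] $\rho(t_2)\notin F$,
\item[\rm(b)] $q(t_2,0)=0$ and $d_Yq(t_2,0)\ne0$.
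\end{itemize}
Then $\rho(t_0)\notin F$.
\end{prop}

\begin{proof}
Let $\epsilon>0$ be small. We use the results of Section \ref{ev} on $I=[t_1-\epsilon,t_2+\epsilon]$. Choose $\zeta(t)$ with support in the interior of $I$ and equal to $1$ on $[t_1,t_2]$. Write $\zeta'=\zeta_1+\zeta_2$, with $\zeta_j$ supported within distance $\epsilon$ of $t_j$. Let $\vartheta(\tau)$ and $\chi'(Y)$ be cutoff functions equal to $1$ near $0$ and supported in $|\tau|<\epsilon$ and $|Y|<\epsilon$. Put $w=\zeta\,\vartheta(hD_t)Uu$. Then
\begin{equation}\label{re.4}
\chi'^wLw=f_1+\zeta_2\chi'^w\vartheta Uu,\qquad
f_1=\chi'^w\big(\zeta\vartheta L+\zeta[L,\vartheta]+\zeta_1\vartheta\big)Uu .
\end{equation}

We claim that $\|f_1\|$ is bounded by an expression like the right hand side of (\ref{re.1}). For the first term this follows from (\ref{re.3}). The operator in the second term has a uniformly bounded symbol and is microlocalized where $\tau\ne0$, hence where $p\ne0$. The third term is microlocalized near the controlled point $\rho(t_1)$.

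In case (a), the term with $\zeta_2$ in (\ref{re.4}) has the same kind of bound. Let $\chi''(Y)$ be equal to $1$ at $0$, with $\chi'=1$ near its support. Proposition \ref{ev4} then gives an estimate of the type (\ref{re.1}) for $\chi''^ww$. Since $\chi''^w\zeta\vartheta U$ is elliptic at $\rho(t_0)$, this point is controlled.

In case (b), put $b=q(t_2,\cdot)$. As in the first part of the proof of Proposition \ref{fa1}, we have $q=ab$ for $Y$ in a neighborhood of $0$ that is independent of $\epsilon$. Here $a\ge0$ and $a(t_2,0)=1$, and we extend $a$ to a non-negative element of $\cS$. Let $S(t,Y)\ge0$ be the integral in (\ref{ev.4}), for our interval $I$. Then
$$S(t_2,0)-S(t_0,0)\ge\int_{t_0}^{t_2}a(t,0)\,dt=:3\delta>0 .$$
If $\epsilon$ is small enough, we therefore have
$$S(t,Y)\ge S(t_0,0)+2\delta\quad\hbox{for }t\in I,\ t\ge t_2-2\epsilon,\ |Y|\le2\epsilon .$$
Choose $\psi_0\le0$ with $\psi_0(0)=0$ and $\psi_0\le-S(t_0,0)-2\delta$ near $\supp\nabla\chi'$. Then $\psi=\psi_0-S$ satisfies $\psi\le\psi(t_0,0)-2\delta$ in a neighborhood of
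$$(\supp\zeta_2\times\supp\chi')\ \cup\ (I\times\supp\nabla\chi').$$
Let $\chi_-$ be supported in that neighborhood and equal to $1$ near the displayed set. Let $L'$ be $L$ with $q$ replaced by $ab$. By (\ref{re.4}),
$$
L'\chi'^ww=f_1+\chi_-^wf_2+\cO(h^\infty)u,\qquad f_2=\zeta_2\chi'^w\vartheta Uu+[L,\chi'^w]w,
$$
and $\|f_2\|\le C\|u\|$. We apply Proposition \ref{ev3} with $\chi_+$ equal to $1$ at $(t_0,0)$ and supported close to that point. This shows that $\rho(t_0)$ is controlled.
\end{proof}

We recall Bony's theorem (\cite{Bo}, \cite[Theorem 8.5.11]{Ho}): {\it a closed set $F$ is invariant under the flow of a smooth real vector field $V$ if and only if $V\varphi(\rho)=0$ whenever $\varphi$ is smooth and real and $\varphi|_F$ has a local maximum at $\rho$.}

\begin{prop}\label{re4}
The set $F$ is empty.
\end{prop}

\begin{proof}
Since $F\subset\cK$, we know that $dp\ne0$ on $F$ and that $F$ has no non-empty invariant subset. Choose a complete Riemannian metric on $\cM$, invariant under the dilations in the homogeneous case. Let $F_1$ be the closed subset of $F$ where $H_{\Re p}$ and $H_{\Im p}$ span a line. These lines extend to a smooth line field near $F_1$, namely the eigenspace for the largest eigenvalue of $H_{\Re p}\otimes H_{\Re p}+H_{\Im p}\otimes H_{\Im p}$. By an {\it arc} we mean a unit speed integral curve of this line field that is contained in $F_1$.

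An arc defined on all of $\R$ would be an invariant set. An arc defined on a half-line would produce one defined on $\R$: we shift the parameter, dilate in the homogeneous case, and pass to a limit by compactness. So every maximal arc is defined on a compact interval, possibly reduced to a point. It is embedded, since otherwise it would be periodic.

Assume that $F\ne\emptyset$. As $F$ is not invariant, Bony's theorem gives $\rho\in F$ and a real smooth function $\varphi$ such that
$$\varphi(\rho)=0,\qquad \varphi\le0\hbox{ on }F\hbox{ near }\rho,\qquad H_p\varphi(\rho)\ne0 .$$
Let $\gamma$ be the maximal arc through $\rho$ if $\rho\in F_1$, and let $\gamma=\{\rho\}$ otherwise. If $\gamma$ is not a point, the derivative of $\varphi$ along $\gamma$ is non-zero at $\rho$. Then $\rho$ is an end point, and $\varphi$ decreases as we move into $\gamma$. In all cases we can therefore find a real function $t$, equal to $-\varphi$ near $\rho$, with $H_pt\ne0$ on $\gamma$. In the coordinates of Lemma \ref{re2},
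$$\gamma=\{\rho(t);\ 0\le t\le t_*\},\qquad\rho=\rho(0),$$
and $\rho(t_1)\notin F$ for $t_1<0$ close to $0$.

There is a $t_2>t_*$ in $J$ for which (a) or (b) of Proposition \ref{re3} holds. If not, then for all $t>t_*$ in $J$ we would have $\rho(t)\in F$, hence $q(t,0)=0$, and also $d_Yq(t,0)=0$. So $H_p=e\,\partial_t$ at these points, and by continuity at $\rho(t_*)$. Then $\gamma$ would be contained in a longer arc, contrary to its definition.

Proposition \ref{re3}, with $t_0=0$, now gives $\rho\notin F$. This is a contradiction.
\end{proof}

It remains to deduce the theorems.

\medskip
\begin{proofof} Theorem \ref{in3}.
All points are controlled, so (\ref{re.1}) holds with $\chi_1=\chi$. Since $1-\chi$ is elliptic on $\supp\chi_0$, we have $\|\chi_0u\|\le C\|(1-\chi)u\|+\cO(h^\infty)\|u\|$. Take $\lambda=1+|z|/h$ and $M=C_1+1$. Then
$$
\|u\|\le\|\chi u\|+\|(1-\chi)u\|\le Ce^{C\lambda}\Big(\frac1h\|(P-z)u\|+\|(1-\chi)u\|\Big)+\frac12\|u\|,
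$$
where $C$ is independent of $C_1$. This gives (\ref{in.3}).
\end{proofof}

\begin{proofof} Theorem \ref{in2}.
Let $P$ again denote the original operator. Let $1=\sum_{j\ge0}\Pi_j$ be a Littlewood--Paley decomposition, defined by functions of a Laplacian on $X$, and put
$$a_j=2^{j(s+m-1)}\|\Pi_ju\|.$$
We have $a_j\le C2^{Nj}$ for some $N\ge0$, and we must show that $a=(a_j)\in\ell^2$.

For $h=2^{-j}$ and $j\ge1$, the operator $\Pi_j$ is an $h$-pseudodifferential operator microlocalized in a fixed compact subset of $\cM$. So (\ref{re.1}) holds with $\chi_1$ replaced by $\Pi_j$. Choose $j_1$ such that $\widetilde\Pi_j=\sum_{|k-j|\le j_1}\Pi_k$ equals $1$ microlocally near that compact set and near the supports of $\chi_0$ and $\chi_2$. Notice that $j_1$ does not depend on $\lambda$. We fix $\lambda$ and apply (\ref{re.1}) to $\widetilde\Pi_ju$. For large $j$ we get
$$
a_j\le e^{C\lambda}\big(h^{-s}\|\chi_2Pu\|+h^{-(s+m-1)}\|\chi_0u\|+\cO(h^\infty)\big)+C'e^{-\lambda}\sum_{|k-j|\le j_1}a_k,
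$$
with $C'$ independent of $\lambda$. The expression in parentheses is square summable in $j$, because $Pu\in H^s$ and $\supp\chi_0$ does not meet $\WF_{s+m-1}(u)$. Thus
$$a\le b+\theta\,\Gamma a,\qquad \theta=C'e^{-\lambda},\quad(\Gamma a)_j=\sum_{|k-j|\le j_1}a_k,$$
where $0\le b\in\ell^2$ also accounts for the finitely many remaining $j$. Choose $\lambda$ so large that $\theta(2j_1+1)2^{Nj_1}\le1/2$. Then $((\theta\Gamma)^ka)_j\le C2^{-k}2^{Nj}\to0$ as $k\to\infty$. Iterating the inequality, we get $a\le\sum_{k\ge0}(\theta\Gamma)^kb\in\ell^2$.
\end{proofof}

\begin{proofof} Theorem \ref{in1}.
We follow the duality argument of \cite{DuHo}. The assumptions remain valid when $K$ is replaced by a small enough compact neighborhood $K'$. This is clear for (P). For (\ref{in.2}), notice that the largest invariant subset of $p^{-1}(0)$ over $K'$ is closed and conic. If it were non-empty for every $K'$, the intersection of these sets would be a non-empty invariant subset of $\cK$.

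The symbol $\overline p$ satisfies the same assumptions as $p$. By Theorem \ref{in2}, if $v\in{\mathcal E}'(K')$ and $P^*v\in H^\sigma$, then $v\in H^{\sigma+m-1}$. In particular $N(K')\subset C^\infty$. The closed graph theorem gives, for such $v$,
\begin{equation}\label{re.5}
\|v\|_{H^{\sigma+m-1}}\le C\big(\|P^*v\|_{H^\sigma}+\|v\|_{H^{\sigma+m-2}}\big).
\end{equation}
By Rellich's theorem $N(K')$ has finite dimension. It decreases to $N(K)$ when $K'$ decreases to $K$, so we can fix $K'$ with $N(K')=N(K)$. Another application of Rellich's theorem removes the last term in (\ref{re.5}), if we replace the left hand side by the distance from $v$ to $N(K)$.

Take $\sigma=1-m-s$. If $f\in H^s_{\rm loc}$ is orthogonal to $N(K)$, we get
$$|(f|v)|\le C\|P^*v\|_{H^{1-m-s}},\qquad v\in C_0^\infty(K').$$
By the Hahn--Banach theorem there is $u\in H^{s+m-1}_{\rm loc}$ with $(f|v)=(u|P^*v)$ for all these $v$. Then $Pu=f$ in the interior $V$ of $K'$.
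\end{proofof}

\section{Examples}\label{ex}

Let $P$ be a differential operator of order $m=2k+1$ on $\R_t\times\R^d_y$, with smooth coefficients and principal symbol
$$
p=\tau(\tau^2+|\eta|^2)^k+iq(t,y,\eta).
$$
Here $q$ is a real homogeneous polynomial of degree $m$ in $\eta$, satisfying (\ref{fa.1}). Taking $e=(\tau^2+|\eta|^2)^{-k}$, we see that (P) holds. The integral curves of $H_{\Re p}$ in $\tau=0$ are the $t$-lines, so (\ref{in.2}) holds over every compact set. Theorem \ref{in1} thus applies on arbitrarily large balls, for arbitrary lower order terms and with no assumption on the zeros of $q$.

Next, consider the convection--diffusion operator
$$
P=-h^2\Delta+h\alpha(x)(x_1\partial_{x_2}-x_2\partial_{x_1}),\qquad 0\le\alpha\in C_0^\infty(\R^2),\quad\alpha\not\equiv0 .
$$
Its symbol is $p=\xi^2+i\alpha(x)(x_1\xi_2-x_2\xi_1)$, and every $z_0>0$ is an interior point of the range. The angular momentum is constant along the $H_{\xi^2}$ flow, so $p-z_0$ satisfies (P). The trajectories leave every compact set. Let $\Omega\Subset\R^2$ be open and take $\chi=1$ near $\overline\Omega\times\{\xi^2=z_0\}$. For $u\in C_0^\infty(\Omega)$, the last term in (\ref{in.3}) can be estimated by ellipticity. We get
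$$
\|u\|\le\frac{C_0}{h}\exp\Big(\frac{C_0}h|z-z_0|\Big)\|(P-z)u\|,\qquad|z-z_0|\le C_1h\ln\frac1h .
$$

To compare with \cite{DeSjZw, Sj}, assume that $P-z_0$ is elliptic outside a compact subset of $T^*X$ and is Fredholm of index $0$, as it is there. Assume also that $\Re(p-z_0)\ge0$ near $p^{-1}(z_0)$, and that no maximal integral curve of $H_{\Im p}$ stays in that set. Then (P) holds, as we see with $e=i$, and so does (\ref{in.2}). With $\chi=1$ near $p^{-1}(z_0)$, the estimate (\ref{in.3}) becomes (\ref{in.1}).

This case already shows that the form of (\ref{in.3}) is optimal. Let $P=hD_t+i\beta(t)$ on $\R$, where $\beta\ge0$ is smooth, vanishes exactly on $[0,1]$ and equals $1$ for large $|t|$. Let $\zeta$ be equal to $1$ for $t\le2/3$ and to $0$ for $t\ge1$. For small $y\ge0$, put
$$u(t)=\zeta(t)\exp\frac1h\Big(\int_0^t\beta\,ds-yt\Big).$$
Then $(P-iy)u=-ih\zeta'e^{-yt/h}$. Hence $\|(P-iy)^{-1}\|\ge(Ch)^{-1}e^{y/(3h)}$. The non-trapping assumption cannot be dropped, as is shown by $hD_t$ on the circle.

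In Theorem \ref{in2} it is important that $\WF_{s+m-1}(u)$ is considered as a whole. Take $P=D_{x_1}+iD_{x_2}$ on $\R^3$ and
$$u(x)=\int_1^\infty e^{ix_3\eta}\,\eta^{x_1+ix_2}\,d\eta .$$
Then $Pu=0$, and $\WF_s(u)$ is the part of $\{x_3=\xi_1=\xi_2=0,\ \xi_3>0\}$ where $x_1\ge-s-1/2$. This set is non-empty and non-trapping, but its projection is not compact. In particular, $H^s$ regularity does not propagate along these two-dimensional bicharacteristics.

We close with a remark on condition $(\Psi)$. By Lerner's example \cite{Le94}, it cannot replace (P) in Theorem \ref{in1}. However, Theorem \ref{in2} only requires (P) near $\WF_{s+m-1}(u)$. If $p$ satisfies $(\Psi)$, then $P^*$ is microlocally subelliptic at each characteristic point where some iterated Poisson bracket of $\Re p$ and $\Im p$ is non-zero, by the theorem of Egorov and H\"ormander \cite[Theorem 27.1.11]{Ho}. Such points do not belong to $\WF_{\sigma+m-1}(v)$ when $P^*v\in H^\sigma$. So Theorem \ref{in1} remains valid, with the same proof, if $(\Psi)$ holds near $\cK$ and (P) holds near the part of $\cK$ where all these brackets vanish.

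\end{document}
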